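\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{conv}[thm]{Convention}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Out}{\mathrm{Out}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\CV}{\mathrm{CV}}
\newcommand{\FF}{\mathcal{FF}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\inv}{^{-1}}

\title{Convex cocompact surface subgroups of $\Out(F_N)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, for every sufficiently large prime $p$, the group $\Out(F_{2p})$ contains a closed hyperbolic surface group whose orbit maps to the free factor graph are quasi-isometric embeddings and whose nontrivial elements are all atoroidal iwips. In particular, a convex cocompact subgroup of $\Out(F_N)$ need not be virtually free.

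The subgroups are given by explicit Nielsen moves, and the proof does not use train tracks. By a theorem of Dowdall and Taylor, the corresponding extensions of $F_{2p}$ are word-hyperbolic.
\end{abstract}

\maketitle

\section{Introduction}

Subgroups of mapping class groups are often studied by comparison with Kleinian groups, with Teichm\"uller space in the place of hyperbolic space. For $\Out(F_N)$ this place is taken by Outer space $\CV_N$, and the elements that most resemble loxodromic isometries are the atoroidal iwips (see Section~\ref{s:prelim} for definitions). Such an element has North-South dynamics on the compactification of $\CV_N$ \cite{LL}, and its two fixed points are given by $\R$-trees on which $F_N$ acts freely. Kapovich and Lustig \cite{KL11} showed that the projective class of every minimal free $F_N$-tree has virtually cyclic stabilizer. From this they recovered a form of the Tits alternative due to Bestvina, Feighn and Handel \cite{BFH}: a subgroup containing an iwip $\varphi$ is either virtually cyclic, or it contains a free group generated by high powers of $\varphi$ and of a conjugate of $\varphi$.

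These free groups are the Schottky groups of the theory. The purpose of this paper is to show that quasi-Fuchsian surface groups also have a counterpart. Following \cite{DT,HH}, a finitely generated subgroup of $\Out(F_N)$ is called \emph{convex cocompact} if its orbit maps to the free factor graph $\FF_N$ are quasi-isometric embeddings. We prove:

\begin{thm}\label{main}
For every sufficiently large prime $p$ there is a convex cocompact subgroup $Q\le \Out(F_{2p})$ which is isomorphic to the fundamental group of a closed orientable surface of genus at least $2$.

Moreover, every nontrivial element of $Q$ is an atoroidal iwip.
\end{thm}

This follows from Theorem~\ref{thm:cc} below. The group $Q$ has finite index in the fundamental group of an explicit triangulated surface of genus $5$. We have not tried to make the rank or the genus small.

Convex cocompactness was introduced for mapping class groups by Farb and Mosher, who asked whether a convex cocompact subgroup can fail to be virtually free, and whether it can be a closed surface group \cite[Questions 1.7 and 1.9]{FM}. Theorem~\ref{main} answers the $\Out(F_N)$ version of both questions. To our knowledge, all convex cocompact subgroups of $\Out(F_N)$ in the literature are virtually free. They include the Schottky groups of \cite{BFH,KL10}, the examples with torsion in \cite{DT}, and random subgroups \cite{TT}.

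The closest earlier result is due to Kent and Leininger \cite{KeL}, who constructed purely pseudo-Anosov surface subgroups of mapping class groups; their paper leaves convex cocompactness open. A mapping class of a punctured surface permutes the peripheral conjugacy classes, so it is never atoroidal. Thus the groups in Theorem~\ref{main} cannot come from mapping class groups.

We now outline the argument. The group $F_{2p}$ has index $p$ in $\Phi=\langle z\mid z^p\rangle * F(s,t)$, and we use Nielsen moves such as $s\mapsto s z^g t z^g$, twisted by a \emph{label} $g\in\Z/p$. A move on the right of $s$ commutes with a move on the left of $s$, whatever their labels. Also, three suitable moves with a common label compose to an inner automorphism. In Section~\ref{s:construction} we assemble a closed surface from these two relations. The labels are required to agree only along certain trees in the universal cover, and we choose the labels of nearby trees to be independent. A geodesic crosses many of these trees exactly once, which severely limits cancellation. In Section~\ref{s:visits} we deduce that along a geodesic every conjugacy class grows exponentially away from the place where it is shortest. In Section~\ref{s:proof} we show that if two classes are shortest at distant places, then in between their Whitehead graph is connected and has no cut vertex. Hence they do not lie in a common proper free factor, and this gives the lower bound for distances in $\FF_{2p}$.

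Several ingredients have been used before. The growth property is the flaring of Bestvina and Feighn \cite{BF92}. Projecting to the place of minimal length is a basic device of \cite{MM,BF14}, and Algom-Kfir \cite{AK} combined it with Whitehead graphs along the axis of a single iwip. Without labels, our two relations are those behind Brady's complex for $\Aut(F_2)$ \cite{Br}. Passing from $\Phi$ to $F_{2p}$ is analogous to the branched covering trick used in \cite{KeL}.

Mosher \cite{Mo} and Mitra \cite{Mi} asked about hyperbolic extensions of non-elementary hyperbolic groups beyond those with free quotient. Theorem~\ref{main} and the main theorem of \cite{DT} give such extensions (see Section~\ref{s:ext}):

\begin{cor}\label{cor:ext}
Let $Q$ be as in Theorem~\ref{main}. Then:
\begin{enumerate}
\item The limit set of $Q$ in the Gromov boundary $\partial\FF_{2p}$ is a circle.
\item The preimage of $Q$ in $\Aut(F_{2p})$, an extension of $F_{2p}$ with quotient $Q$, is word-hyperbolic.
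\end{enumerate}
\end{cor}

\section{Preliminaries}\label{s:prelim}

Let $N\ge3$. The \emph{free factor graph} $\FF_N$ has as vertices the conjugacy classes of nontrivial proper free factors of $F_N$. Two vertices are adjacent if they have nested representatives. An element of $\Out(F_N)$ is an \emph{iwip} if no positive power fixes a vertex of $\FF_N$. It is \emph{atoroidal} if no positive power fixes a nontrivial conjugacy class of $F_N$.

A \emph{rose} is a graph with one vertex, and its edges are called \emph{petals}. A rose marked by an isomorphism from $F_N$ to its fundamental group defines a point of $\CV_N$, on which we let $\Out(F_N)$ act on the left. A nontrivial conjugacy class is represented in a marked rose by an immersed loop. The \emph{Whitehead graph} of a set of classes has as vertices the $2N$ directions at the vertex of the rose. Two directions are joined if one of the loops turns from one to the other.

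\begin{thm}[Whitehead \cite{Wh}, Stallings \cite{St}]\label{thm:Wh}
If two nontrivial conjugacy classes have representatives in the same proper free factor of $F_N$, then in every marked rose their Whitehead graph is disconnected or has a cut vertex.
\end{thm}

\begin{conv}[Words and turns]
Let $p$ be a prime, let $G=\langle z\mid z^p\rangle$, and let $\Phi=G*F(s,t)$. The \emph{letters} are $s^{\pm1},t^{\pm1}$. We write words so that any two consecutive letters are separated by a possibly trivial power of $z$. The place between the letters in a subword $x z^\gamma y$ is a \emph{turn}, with \emph{directions} $x\inv,y$ and \emph{angle} $\gamma\in\Z/p$. Reading the word backwards changes the sign of the angle. The turn is a \emph{loop} if $x\inv=y$. A word is \emph{reduced} if all its loops have nonzero angle. Every element not conjugate into $G$ determines a reduced cyclic word, whose \emph{length} is its number of letters, or equivalently of turns.
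\end{conv}

Let $\chi:\Phi\to G$ be one of the $p^2$ retractions. View $\Phi$ as the fundamental group of a graph of groups with one vertex group $G$ and two edges $s,t$. Then $\ker\chi$ acts freely on the Bass-Serre tree, and the quotient is a rose $R_\chi$ with $2p$ petals. The group $G=\Phi/\ker\chi$ acts simply transitively on the petals over $s$, and on those over $t$.

The directions of $R_\chi$ are the pairs $(r,y)$ with $r\in\Z/p$ and $y$ a letter, and $G$ acts by translating $r$. Write a nontrivial element of $\ker\chi$ as $cwc\inv$ with $w$ cyclically reduced. Its immersed loop in $R_\chi$ crosses one petal for each letter of $w$. A turn $xz^\gamma y$ of $w$ contributes to the Whitehead graph the edge
\begin{equation}\label{eq:lift}
\{(r,x\inv),\ (r+\gamma,y)\},
\end{equation}
where $z^r=\chi(cw')$ and $w'$ is the initial segment of $w$ ending with $x$.

\begin{defn}[Moves]
For $u\in\{s^{\pm1}\}$, $v\in\{t^{\pm1}\}$ and $g\in\Z/p$, let $M(u,v,g)$ be the automorphism of $\Phi$ which fixes $z$ and $t$ and sends $u$ to $uz^gvz^g$. We call $s$ the \emph{active} letter and $t$ the \emph{passive} letter.
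\end{defn}

\begin{lem}\label{lem:rel}
\begin{enumerate}
\item The inverse of $M(u,v,g)$ is $M(u,v\inv,-g)$.
\item The moves $M(s,v,g)$ and $M(s\inv,v',g')$ commute.
\item Let $\theta$ fix $z$, and let $\theta(u)=vz^gu\inv z^g$ and $\theta(v)=u\inv$. Then $\theta^3$ is inner.
\end{enumerate}
\end{lem}

\begin{proof}
Parts (1) and (2) are immediate. For (3), we have $\theta^2(v)=z^{-g}uz^{-g}v\inv$, and hence $\theta^3(v)=z^{-g}vz^g$. Applying $\theta$ and inverting gives $\theta^3(u)=z^{-g}uz^g$.
\end{proof}

\section{Grids, families and labels}\label{s:construction}

We first construct a triangulated surface with directed edges. Triangulate an infinite horizontal strip by placing vertices from left to right, each on the top or on the bottom line. Join each vertex to the preceding vertex on the top line and to the preceding vertex on the bottom line, and direct both edges away from the new vertex. Do this for the two periodic patterns
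\[
\text{top, bottom, top, bottom}\qquad\text{and}\qquad\text{top, top, bottom, bottom}.
\]
Dividing by the displayed periods gives two annuli, each with two vertices on each boundary circle. In the first annulus every vertex receives one edge from the opposite circle. In the second, it receives none or two.

Match the boundary circles of the two annuli, top with top and bottom with bottom, respecting vertices and directions. For each of the four matched pairs of edges, take a new triangle and glue two of its sides to these edges, so that their heads meet at a vertex of the triangle. The result $Y$ is a torus with four holes. It has four vertices, and its boundary consists of one undirected loop at each vertex. Going around a vertex, one meets in order
\begin{equation}\label{eq:fan}
\text{boundary},\ \ 2\text{ outgoing edges},\ \ b\text{ incoming edges},\ \ 2\text{ outgoing edges},\ \ \text{boundary},
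\end{equation}
where $b=3$ or $b=5$. Exactly one of the triangle corners at this vertex lies opposite a boundary edge.

Let $\Sigma$ be the double of $Y$, a closed oriented surface of genus $5$, and let $\Delta$ be its triangulated universal cover. A triangle of $\Delta$ is \emph{positive} or \emph{negative} according to the copy of $Y$ that it covers. The edges covering $\partial Y$ are called \emph{seams}. Every vertex has degree $16$ or $20$, so $\Delta$ is CAT(0) when its triangles are made equilateral.

\begin{defn}[Grids]
To a vertex $K$ of $\Delta$ of degree $4m$ we associate the \emph{grid} $[0,m]^2$, divided into unit squares. Its \emph{rim} is the embedded closed lattice path starting at $(0,0)$ with the following compass directions:
\[
\begin{array}{ll}
\mathtt{EEE\ NE\ NNN\ \ WWW\ SW\ SSS} & \text{if } m=4,\\
\mathtt{EEE\ NENE\ NNN\ \ WWW\ SWSW\ SSS} & \text{if } m=5.
\end{array}
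\]
We match the rim edges, in this order, with the triangles at $K$ in counterclockwise order, starting with the first positive one. The edges of $\Delta$ at $K$ then correspond to the lattice points of the rim. By \eqref{eq:fan}, the seams correspond to the \emph{tips} $(0,0)$ and $(m,m)$, the outgoing edges to the \emph{straight points} of the rim, and the incoming edges to the remaining points, called \emph{bends}.

A \emph{lane} is a row or a column of squares. Each lane is crossed by exactly two rim edges, and the corresponding triangles are called \emph{partners at $K$}.
\end{defn}

The rim is symmetric about the diagonal, and this symmetry corresponds to the exchange of the two copies of $Y$. We record a consequence:
\begin{equation}\label{eq:apex}
\parbox{0.85\textwidth}{Exactly two triangles at $K$ have a seam as their side opposite $K$. The rim edge of one of them is horizontal, and that of the other is vertical.}
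\end{equation}

\begin{lem}\label{lem:rim}
\begin{enumerate}
\item The two rim edges of a lane are separated, on each side, by at least three other rim edges.
\item Let $x,x'$ be rim points at distance $d\ge2$ along the rim. Then at least two lanes separate $x$ from $x'$. If these are exactly one row and one column, then $d=2$. If $d\ge3$, then some separating lane has no rim edge incident to $x$ or $x'$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) For a column the two sides contain $\mathtt{NNN}$ and $\mathtt{SSS}$. For a row they contain $\mathtt{EEE}$ and $\mathtt{WWW}$.

\smallskip\noindent
(2) Suppose first that $d\le4$. By (1), the $d$ edges of the arc from $x$ to $x'$ cross distinct lanes, so these are exactly the separating lanes. If $d\ge3$, take the second edge of the arc. A rim edge incident to $x$ or $x'$ is different from it and at most three places away, so it crosses a different lane.

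If some coordinate of $x$ and $x'$ differs by at least $3$, the claims hold with a middle lane. So assume that both coordinates differ by at most $2$. If $x$ and $x'$ lie on the same monotone half of the rim, then $d\le4$. Otherwise the values of $|a-b|$ at these two points $(a,b)$ are positive, with sum at most $4$. If one value is $1$, then that point is next to a tip and $d\le3$. If both are $2$, the points are mirror images $(a+2,a)$ and $(a,a+2)$. Then either $d=4$, or both are re-entrant corners of the rim. In the last case four lanes separate them, and the rim edges at $x$ and $x'$ cross none of these.
\end{proof}

A \emph{family} is an equivalence class of triangles of $\Delta$ under the relation generated by being partners. Each lane belongs to one family.

\begin{lem}\label{lem:family}
Suppose that two different lanes of one family lie in the grids of $K$ and $K'$. Then $K\ne K'$, and there is a unique shortest edge path $K=K_0,\dots,K_{k+1}=K'$. Moreover, there are triangles $T_0,\dots,T_k$ such that $T_i$ contains the edge $K_iK_{i+1}$, the triangles $T_{i-1},T_i$ are partners at $K_i$, and $T_0$ and $T_k$ correspond to rim edges of the first and the second lane, respectively.
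\end{lem}

\begin{proof}
Choose a shortest sequence $T_0,\dots,T_k$ from a triangle of the first lane to a triangle of the second, in which $T_{i-1},T_i$ are partners at some vertex $K_i$. Put $K_0=K$ and $K_{k+1}=K'$. A triangle has only one partner at each vertex, so minimality gives $K_i\ne K_{i+1}$ for all $i$. By Lemma~\ref{lem:rim}(1), the edge path $K_0,\dots,K_{k+1}$ makes an angle of at least $\pi$ on each side at each interior vertex. It is therefore the CAT(0) geodesic between its endpoints, and every other path between them is longer.
\end{proof}

The stabilizer of a family in $\pi_1\Sigma$ acts freely and cocompactly on the connected graph formed by its triangles and partnerships. So it is finitely generated. By Scott's theorem \cite{Sc}, it is an intersection of subgroups of finite index. Call two families \emph{close} if they have vertices at edge distance at most $1000$. There are finitely many $\pi_1\Sigma$-orbits of close pairs. Hence there is a normal subgroup $Q_0\le\pi_1\Sigma$ of finite index such that distinct close families lie in distinct $Q_0$-orbits.

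\begin{conv}[Labels]\label{conv:labels}
Number the $Q_0$-orbits of families from $1$ to $h$, and let $p$ be any prime larger than $10^{4h+4}$. The families in the $j$-th orbit, and their lanes, receive the \emph{label} $10^{4j}\in\Z/p$.

The labels of distinct, pairwise close families are then \emph{independent}: an integer combination of them with coefficients of absolute value at most $4000$ vanishes in $\Z/p$ only if all coefficients are zero.
\end{conv}

We now build a $2$-complex $Z$ from the disjoint union of the grids. For each edge $KK'$ of $\Delta$, join the two corresponding rim points by an edge, called a \emph{bridge}. For each triangle of $\Delta$, attach a hexagon along its three rim edges and three bridges. Collapsing each grid to a point turns $Z$ into $\Delta$, so $Z$ is simply connected.

We assign an automorphism of $\Phi$ to every oriented edge of $Z$. A grid edge crossing a lane with label $g$ carries
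\[
\mathtt E: M(s,t,g),\quad \mathtt N: M(s\inv,t\inv,g),\quad
\mathtt W: M(s,t\inv,-g),\quad \mathtt S: M(s\inv,t,-g).
\]
Thus the three rim edges of a triangle $T$, oriented counterclockwise around their grids, carry moves $M(u,v,g_T)$ with the same $g_T$. This is the label of the family of $T$, multiplied by the sign of $T$. We call $(u,v)$ the \emph{pair} of the edge.

Consider the bridge from the grid of $K$ to that of $K'$. Of the two triangles containing $KK'$, exactly one has its rim edge at $K$ ending at the bridge. Its rim edge at $K'$ then starts at the bridge. If these edges have pairs $(u,v)$ and $(\bar u,\bar v)$, the bridge carries the renaming
\begin{equation}\label{eq:bridge}
u\mapsto\bar v,\qquad v\mapsto\bar u\inv,\qquad z\mapsto z.
\end{equation}
Note that it exchanges the active and the passive letter. An edge path carries the automorphism obtained by applying those of its edges one after another.

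\begin{prop}\label{prop:flat}
Opposite edges of $Z$ carry inverse automorphisms, and every closed edge path carries an inner automorphism.
\end{prop}

\begin{proof}
For grid edges the first claim is Lemma~\ref{lem:rel}(1). For a bridge, keep the notation of \eqref{eq:bridge}. Let the other triangle have pair $(u^a,v^b)$ at $K$ and pair $(\bar u^{\bar a},\bar v^{\bar b})$ at $K'$. The opposite bridge sends $\bar u^{\bar a}$ to $v^b$ and $\bar v^{\bar b}$ to $u^{-a}$. This is inverse to \eqref{eq:bridge} exactly when $(\bar a,\bar b)=(-b,-a)$. Now $(a,b)$ equals $(1,1)$ at a straight point, $(-1,-1)$ at a bend, and $(-1,1)$ at a tip. A bridge joins a straight point to a bend, or two tips, so the condition holds.

Squares carry the identity by Lemma~\ref{lem:rel}(2). A rim edge of $T$ followed by a bridge sends $u$ to $\bar vz^{g_T}\bar u\inv z^{g_T}$ and $v$ to $\bar u\inv$. So hexagons carry inner automorphisms by Lemma~\ref{lem:rel}(3). Since $Z$ is simply connected, this suffices.
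\end{proof}

Fix a vertex $x_0$ of $Z$ and a retraction $\chi_0$, and put $F=\ker\chi_0\cong F_{2p}$. A path from $x_0$ to a vertex $x$ carries an automorphism $\psi_x$ fixing $z$. Then $\chi_0\psi_x\inv$ is a retraction, and $\psi_x|_F$ marks the associated rose. By Proposition~\ref{prop:flat}, the resulting point $R_x\in\CV_{2p}$ does not depend on the path.

\begin{prop}\label{prop:rho}
There are a subgroup $Q\le Q_0$ of finite index and a homomorphism $\rho:Q\to\Out(F)$ such that $R_{qx}=\rho(q)R_x$ for all $q\in Q$ and all vertices $x$ of $Z$.
\end{prop}

\begin{proof}
The group $Q_0$ preserves the automorphisms on the edges. So $\psi_{qx}=\psi_x\psi_{qx_0}$ in $\Out(\Phi)$, and $\rho_0(q)=\psi_{qx_0}\inv$ defines a homomorphism $Q_0\to\Out(\Phi)$. Its image permutes the finitely many retractions, so the stabilizer $Q_1$ of $\chi_0$ has finite index.

Consider the group of pairs $(q,\psi)$ with $q\in Q_1$ and $\psi\in\Aut(\Phi)$ representing $\rho_0(q)$. It contains $F$, acting by conjugation, as a normal subgroup. The quotient maps to $\Out(F)$ and is a central extension of $Q_1$ by $G$. For closed oriented surface groups, restriction on $H^2(\,\cdot\,;\Z/p)$ is multiplication by the index. Hence the extension splits over any subgroup $Q$ of index $p$ in $Q_1$, and a splitting gives $\rho$.
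\end{proof}

\section{Visits, splits and merges}\label{s:visits}

Fix a shortest edge path $K_0,\dots,K_{n+1}$ in $\Delta$. For $1\le i\le n$, the edges $K_{i-1}K_i$ and $K_iK_{i+1}$ give an \emph{entry} and an \emph{exit} point on the rim of $K_i$. Their distance $d_i$ along the rim is at least $2$.

\begin{defn}[Itinerary]
The $i$-th \emph{visit} is a shortest lattice path from entry to exit in the grid of $K_i$, chosen as follows. If $d_i=2$, it follows the rim. Otherwise, by Lemma~\ref{lem:rim}(2), it has to move at least twice in some compass direction, and we let it begin and end in that direction. The edges of the visits are called \emph{steps}, and the family of a step is that of the lane it crosses. The visits and the bridges between them form the \emph{itinerary}.

A step is \emph{opening} if no earlier step has the same family, \emph{closing} if no later step does, and \emph{fresh} if it is both. A visit is \emph{fresh} if it contains a fresh step.
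\end{defn}

The reverse of an itinerary is again an itinerary, so everything below also applies backwards.

\begin{prop}\label{prop:visits}
\begin{enumerate}
\item The steps of one visit have distinct families.
\item The first step of each visit is closing, and its last step is opening.
\item If $d_i=d_{i+1}=2$, the last step of visit $i$ and the first step of visit $i+1$ correspond to different triangles.
\item If visit $i$ is not fresh, then $i<n$ and visit $i+1$ is fresh.
\end{enumerate}
\end{prop}

\begin{proof}
Lemma~\ref{lem:family} gives (1). It also shows that the lane of a step which is not closing has a rim edge incident to the exit point. Likewise, the lane of a step which is not opening has a rim edge incident to the entry point. If $d_i\ge3$, part (2) follows from our choice of the visit, and the visit is fresh by Lemma~\ref{lem:rim}(2). If $d_i=2$, part (2) follows from Lemma~\ref{lem:rim}(1).

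If (3) failed, the third vertex of the common triangle would be adjacent to both $K_{i-1}$ and $K_{i+2}$. This contradicts the choice of a shortest path.

For (4) we have $d_i=2$. The last step of visit $i$, with triangle $T$, is opening and hence not closing. So its family occurs again in a visit $j>i$, and Lemma~\ref{lem:family} applies with $T_0=T$. If $j>i+1$, the partner of $T$ at $K_{i+1}$ contains $K_{i+1}K_{i+2}$, so $d_{i+1}\ge3$. If $j=i+1$, visit $i+1$ crosses the lane of $T$. Were $d_{i+1}=2$, its first step would correspond to $T$ by Lemma~\ref{lem:rim}(1), contrary to (3). In both cases $d_{i+1}\ge3$, so visit $i+1$ is fresh.
\end{proof}

We next describe how $M(u,v,g)$ changes a reduced cyclic word. An occurrence of $u\inv$ is treated as an occurrence of $u$ by reading the word backwards. For an occurrence of $u$ in a subword $uz^\gamma y$ there are two possibilities.
\begin{itemize}
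\item If $y=v\inv$ and $\gamma=-g$, the occurrence \emph{merges}: $uz^{-g}v\inv z^\delta$ becomes $uz^{g+\delta}$. The letter $v\inv$ is deleted, the turn after $u$ \emph{dies}, and the angle of the next turn increases by $g$.
\item Otherwise it \emph{splits}: $uz^\gamma$ becomes $uz^gvz^{g+\gamma}$. A letter $v$ is inserted, and a turn of angle $g$ is \emph{born} between $u$ and $v$. The old turn now follows $v$, and its angle increases by $g$.
\end{itemize}
If a turn is affected from both sides, the two changes of its angle cancel. The new word is reduced, because inverse letters that become adjacent are separated either by the unchanged angle of a loop or by an angle $g+\gamma\ne0$. Occurrences of the active letter are never deleted, and a loop cannot die at the next step. Bridges only rename letters. We can thus follow each turn along the itinerary.

\begin{lem}\label{lem:survive}
Suppose that a turn is born at a step $e$ and dies at a step $e'$, within $1000$ consecutive visits. Then $e$ is not closing, $e'$ is not opening, and they lie in different visits. Moreover, no fresh step between them changes the angle of the turn.
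\end{lem}

\begin{proof}
Write $g_f$ for the label of a step $f$. The angle is $\pm g_e$ at birth and $\pm g_{e'}$ just before death. Each intermediate step $f$ changes it by $c_fg_f$ with $c_f\in\{0,\pm1\}$. Hence
\[
\pm g_e+\sum_{e<f<e'}c_fg_f\pm g_{e'}=0.
\]
By independence, the total coefficient of each family is zero. All claims follow, using Proposition~\ref{prop:visits}(1).
\end{proof}

Let $\alpha$ be a nontrivial conjugacy class of $F$. We carry it to the start of the itinerary and follow it from there. For $0\le i\le n$, let $\ell_i=\ell_i(\alpha)$ be its length at the bridge of $K_iK_{i+1}$, which we call \emph{position} $i$. Let $m_i$ be the number of occurrences of the active letter in the grid of $K_i$. This number is constant during visit $i$, and $\ell_i=m_i+m_{i+1}$. Each split at the last step of a visit inserts a letter which is active in the next one. Therefore
\begin{equation}\label{eq:m}
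m_k\le m_{k+1}+\#\{\text{merges at the last step of visit }k\}.
\end{equation}

\begin{prop}[Flaring]\label{prop:flare}
If $50\le i\le n-50$, then $\max\{\ell_{i-50},\ell_{i+50}\}\ge100\,\ell_i$.
\end{prop}

\begin{proof}
Consider the visits between positions $a<b$, where $b-a\le1000$. By Lemma~\ref{lem:survive}, a turn born at a closing step is still present at position $b$. A turn dying at an opening step was already present at position $a$. So closing steps produce at most $\ell_b$ splits in total, and opening steps at most $\ell_a$ merges.

It follows that the sum of $m_k$ over the fresh visits is at most $\ell_a+\ell_b$. By \eqref{eq:m} and Proposition~\ref{prop:visits}, the sum over the other visits is at most $(\ell_a+\ell_b)+m_{b+1}+\ell_a\le2(\ell_a+\ell_b)$. Hence
\[
\sum_{a<k<b}\ell_k\le6(\ell_a+\ell_b).
\]
Put $S_r=\sum_{|k-i|\le r}\ell_k$. For $1\le r\le50$ we get $S_r-S_{r-1}\ge S_{r-1}/6$. Thus
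\[
\ell_{i-50}+\ell_{i+50}\ge\tfrac16\left(\tfrac76\right)^{49}\ell_i\ge200\,\ell_i.\qedhere
\]
\end{proof}

\begin{defn}[Descendants and protected letters]
As long as neither of the two turns adjacent to an occurrence of a letter has died, the subword between them is called its \emph{descendant}. The turns strictly inside the descendant are \emph{inner}. An occurrence of the active letter at the start of visit $i$ is \emph{protected} if neither adjacent turn dies in a visit $k<i+300$.
\end{defn}

A descendant is the image of the letter under the intervening automorphisms, with the powers of $z$ at its two ends dropped. So it does not depend on the rest of the word, and all its inner turns were born on the way.

We also keep track of petals. The first coordinate in \eqref{eq:lift} is the value of the retraction on a prefix, and the retraction is carried along with the word. So translating the petal of an occurrence by an element of $G$ translates the edge path of its descendant by the same element. For the same reason, a step changes the petals of the active letters by a $G$-equivariant bijection. The petal of an inserted letter depends $G$-equivariantly on that of the letter which splits.

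\begin{lem}\label{lem:insert}
Suppose that a fresh step $e$ of visit $k$ inserts a letter, and let $\tau$ be the old turn adjacent to it. Assume that $\tau$ was born in visit $k-300$ or later, and that $e$ does not delete the letter on the other side of $\tau$. Then the inserted letter is protected at the start of visit $k+1$. Moreover, either $e$ changes the angle of $\tau$, or $\tau$ is a loop for as long as the protection lasts.
\end{lem}

\begin{proof}
The new turn survives by Lemma~\ref{lem:survive}. So does $\tau$, if $e$ changes its angle. Otherwise $\tau$ is affected from both sides, and hence lies between two inserted letters $v$ and $v\inv$ whose other turns survive. While $\tau$ is alive, their descendants are mutually inverse. So $\tau$ remains a loop and cannot die.
\end{proof}

\begin{cor}\label{cor:seed}
Suppose that $\ell_i$ is minimal at $i=\mu\le n-103$. Then there is a protected letter at the start of some visit $k\le\mu+103$.
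\end{cor}

\begin{proof}
Put $a=\mu+50$ and $b=\mu+100$. Proposition~\ref{prop:flare} gives $m_b+m_{b+1}\ge100\,\ell_a$. The opening steps between positions $a$ and $b+2$ produce at most $\ell_a$ merges. So \eqref{eq:m} gives $m_{b+1},m_{b+2}\ge48\,\ell_a$. One of these two visits has a fresh step, and at least $47\,\ell_a$ letters are inserted there. At most $2\ell_a$ of them are adjacent to a turn present at position $a$, and at most $\ell_a$ face a deleted letter. Lemma~\ref{lem:insert} applies to the others.
\end{proof}

\begin{lem}\label{lem:split}
While the protection of a letter lasts, every step produces a split in its descendant. At an opening step, all active letters of the descendant split.
\end{lem}

\begin{proof}
At an opening step no inner turn dies, by Lemma~\ref{lem:survive}. This gives the second claim.

For the first, we show inductively that at the start of each visit the descendant has an active letter whose two turns survive until the protection ends. This letter splits at every step of the visit, since the turn at its moving end is one of these two or was born during the visit. The first step is closing. So the letter that it inserts has two surviving turns, and serves for the next visit.
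\end{proof}

\section{Proof that the surface group is convex cocompact}\label{s:proof}

We will show that a growing class takes enough turns to connect the four directions $s^{\pm1},t^{\pm1}$, and that it takes all $G$-translates of these turns. We then apply Theorem~\ref{thm:Wh} to one class growing forwards and one growing backwards.

If a rim edge has pair $(u,v)$, we call $\{u\inv,v\inv\}$ and $\{u\inv,v\}$ the \emph{corners} of its triangle at the initial and at the terminal point. By \eqref{eq:bridge}, the corners of a triangle at the two ends of a bridge agree under the renaming. At a straight point or a bend, the corners of the two adjacent triangles have exactly one direction in common.

\begin{prop}\label{prop:conn}
Consider the descendant of a protected letter at any moment after four complete visits, while the protection lasts. Its inner turns connect the four directions $s^{\pm1},t^{\pm1}$.
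\end{prop}

\begin{proof}
Otherwise there is a non-constant $2$-coloring of the directions in which every inner turn is monochromatic. We carry this coloring backwards.

Let $c'$ be such a coloring just after a step with pair $(u,v)$. By Lemma~\ref{lem:split} we have $c'(u\inv)=c'(v)$. Put $c(u\inv)=c'(v\inv)$, and let $c=c'$ on the other three directions. Then $c$ is non-constant. A turn which dies at this step has directions $u\inv,v\inv$. In a surviving turn, the step can only replace $u\inv$ by $v\inv$, or $v$ by $u\inv$. So all inner turns before the step are monochromatic for $c$.

We thus have non-constant colorings along four consecutive visits, such that
\begin{equation}\label{eq:color}
\parbox{0.85\textwidth}{a step with pair $(u,v)$ changes the color of $u\inv$ from $c(v\inv)$ to $c(v)$, and keeps the other colors.}
\end{equation}
In particular, if the step is a rim edge, the corners of its triangle at both ends are monochromatic. Each visit is of one of three types.

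\smallskip\noindent
\emph{Type I:} $c(t)=c(t\inv)$. By \eqref{eq:color}, every direction $u\inv$ that is moved has this color too. So only one of $s,s\inv$ is moved, and the other is alone in its color throughout the visit.

\smallskip
If $c(t)\ne c(t\inv)$, then \eqref{eq:color} forbids two steps in the same compass direction. By Lemma~\ref{lem:rim}(2), the visit consists of the two rim edges at a bend or at a tip.

\smallskip\noindent
\emph{Type II:} a bend. The pairs are $(u,v)$ and $(u\inv,v\inv)$. At both ends of the visit each color is used twice.

\smallskip\noindent
\emph{Type III:} a tip. The pairs are $(u,v)$ and $(u\inv,v)$. At both ends of the visit one of $t,t\inv$ is alone in its color.

\smallskip
The neighbors of a visit of type II are also of type II. Consider two consecutive visits of this type. The bridge between them does not join tips, since no tip is next to a bend. By Proposition~\ref{prop:visits}(3), the steps on its two sides correspond to different triangles. Their corners are monochromatic and have exactly one direction in common. So one color is used three times, a contradiction.

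Since bridges exchange the two letters, types I and III therefore alternate. Among our four visits there is one of type I, in the grid of a vertex $K$ say, between two of type III. Let $T$ and $T'$ be the triangles of the steps just before and just after this visit. Each has a seam as its side opposite $K$. Their corners at the entry and at the exit point are monochromatic, so both avoid the direction which is alone in its color. They thus contain the same one of $s,s\inv$, which means that the rim edges of $T$ and $T'$ at $K$ are parallel. By \eqref{eq:apex} we get $T=T'$. But then entry and exit are at distance at most $1$ along the rim, a contradiction.
\end{proof}

\begin{prop}\label{prop:double}
Let $1\le i\le n-200$. There is $j$ with $i<j\le i+200$ such that the following holds. The descendant of any letter protected at the start of visit $i$ contains two letters which are inserted at a fresh step of visit $j-1$, satisfy the hypotheses of Lemma~\ref{lem:insert}, are adjacent only to inner turns, and cross different petals. Their places in the descendant do not depend on the protected letter.
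\end{prop}

\begin{proof}
Let $k=i+189$. At least $95$ of the visits $i,\dots,k$ are fresh. By Lemmas~\ref{lem:split} and~\ref{lem:survive}, at position $k$ the descendant has $95$ inner turns born at different fresh steps. Their angles are distinct even up to sign: for any two of them, the label of the earlier birth enters only one of the angles.

There are ten unordered pairs of directions, counting loops. So ten of these turns have the same directions. By \eqref{eq:lift}, they give ten different edges of the Whitehead graph. If the descendant crossed at most three petals over each letter, there would be at most nine such edges. Hence the active letter of visit $k$ or that of visit $k+1$ crosses at least four petals.

This property passes from one visit to the next, because the last step of a visit is opening and all active letters split there. So it holds for visits $k+1$ and $k+2$. One of them is fresh; call it $j-1$. At its fresh step no letter of the descendant is deleted, and the inserted letters cross at least four petals. At most two inserted letters lie at the ends of the descendant. Two of the others are as required. These choices are unaffected by translating the descendant by an element of $G$.
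\end{proof}

\begin{prop}\label{prop:key}
Let $\alpha,\beta$ be nontrivial conjugacy classes with representatives in the same proper free factor of $F$. Suppose that $\ell_i(\alpha)$ is minimal at $i=\mu$ and that $\ell_i(\beta)$ is minimal at $i=\nu$. Then $|\mu-\nu|\le500p$.
\end{prop}

\begin{proof}
Suppose that $\nu>\mu+500p$. Let $B_i$ be the set of petals crossed by letters of $\alpha$ which are protected at the start of visit $i$. We regard it as a subset of $\Z/p$, and call the visit \emph{full} if $B_i=\Z/p$. In Proposition~\ref{prop:double} we have $B_j\supseteq(B_i+r)\cup(B_i+r')$ for some $r\ne r'$. Since $p$ is prime, this gives $|B_j|>|B_i|$ unless $B_i$ is empty or everything. By Corollary~\ref{cor:seed}, there is therefore a full visit $i\le\mu+200p$. Let $j$ be given by Proposition~\ref{prop:double} for this $i$. Let $x$ be the vertex of $Z$ reached after the first step of visit $j$. We study the Whitehead graph $W$ of $\{\alpha,\beta\}$ in $R_x$.

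Apply the same argument to $\beta$ and the reversed itinerary, keeping the numbering of the visits. We find a full visit with index at least $\nu-200p$, and further full visits at gaps of at most $200$. So there is one with index between $j+4$ and $j+204$. By Proposition~\ref{prop:conn}, the descendant at $x$ of one of its protected letters has three inner turns which form a spanning tree on the four directions. As the visit is full, $W$ contains all $p$ lifts of this tree. They are disjoint trees $\Theta_r$, $r\in\Z/p$, which are permuted by translation and cover the vertices of $W$. The angles of these three turns are combinations of labels of steps that come \emph{after} $x$.

Now return to $\alpha$, and take one of the two letters given by Proposition~\ref{prop:double}. At the first step of visit $j$ it splits into $uz^gv$. The turn inside this subword and the two turns bounding it involve all four directions. They are inner turns of the descendant of a letter from the full visit $i$, so $W$ contains all their lifts. By Lemma~\ref{lem:insert}, and because the first step is closing, each of the three turns has one of two properties. Either it is a loop, or its angle involves, with coefficient $\pm1$, the label of a family that does not occur after $x$.

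The lifts of such a turn join $\Theta_r$ to $\Theta_{r+d}$. Here $d$ is the angle of the turn plus a signed sum of at most three angles from the spanning tree. For a loop the sum is empty, and $d\ne0$ since the word is reduced. Otherwise $d\ne0$ by independence of the labels. Hence every vertex of $W$ is joined by an edge to a tree $\Theta_r$ other than its own. Moreover, the lifts of any one of these turns join the $p$ trees in a single cycle, again because $p$ is prime.

Thus $W$ is connected. If a vertex of $\Theta_r$ is removed, the other trees remain connected to each other along the rest of this cycle, and each remaining vertex of $\Theta_r$ is joined to one of them. So $W$ has no cut vertex, contrary to Theorem~\ref{thm:Wh}.
\end{proof}

\begin{thm}\label{thm:cc}
Let $p$ be a prime as in Convention~\ref{conv:labels}, and let $\rho:Q\to\Out(F_{2p})$ be given by Proposition~\ref{prop:rho}. Then:
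\begin{enumerate}
\item[(a)] The orbit maps $Q\to\FF_{2p}$ are quasi-isometric embeddings, and $\rho$ is injective.
\item[(b)] For every $q\ne1$ the element $\rho(q)$ is an atoroidal iwip.
\end{enumerate}
\end{thm}

\begin{proof}
(a) Fix a vertex $K$ of $\Delta$. For $q\in Q$ with $d(K,qK)=n+1\ge2$, take a shortest edge path from $K$ to $qK$. Let $A$ and $A'$ be cyclic free factors given by petals of the roses at positions $0$ and $n$. Their generators have length $1$ there, so their lengths are minimal at these positions.

Let $A=A_0,\dots,A_d=A'$ be a path in $\FF_{2p}$. Let $\alpha_0$ and $\alpha_{d+1}$ be the two generators. For $1\le k\le d$, choose a nontrivial class $\alpha_k$ in the smaller of $A_{k-1}$ and $A_k$. Then $\alpha_k$ and $\alpha_{k+1}$ have representatives in $A_k$, and Proposition~\ref{prop:key} gives
\[
n\le500p\,(d+1).
\]
The factor $A$ belongs to a finite set that does not depend on $q$, and $A'$ belongs to its $\rho(q)$-translate. So, for a fixed vertex $A_*$ of $\FF_{2p}$, there is a constant $C$ such that
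\[
d(A_*,\rho(q)A_*)\ge\frac{d(K,qK)}{500p}-C\qquad\text{for all }q\in Q.
\]
The group $Q$ acts properly and cocompactly on $\Delta$, and orbit maps are always Lipschitz. Hence the orbit map is a quasi-isometric embedding. The kernel of $\rho$ is then finite, so it is trivial because $Q$ is torsion-free.

\smallskip\noindent
(b) By (a), the orbits of $\rho(q)$ in $\FF_{2p}$ are unbounded, so $\rho(q)$ is an iwip. Suppose that a positive power $\rho(q^k)$ fixes a nontrivial class $\alpha$. Along shortest paths from $K$ to $q^{kj}K$, the lengths $\ell_0(\alpha)$ and $\ell_n(\alpha)$ are then bounded independently of $j$, while $n\to\infty$.

Let $\mu$ be a position of minimal length. By Proposition~\ref{prop:flare} and induction, $\ell_{\mu\pm50r}\ge100^{r-1}$ whenever $r\ge1$ and the position exists. A visit has at most ten steps, and a step changes the length by a factor of at most $2$. So $\max\{\ell_0,\ell_n\}\to\infty$, a contradiction.
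\end{proof}

Since $Q$ has finite index in $\pi_1\Sigma$, this proves Theorem~\ref{main}.

\begin{rem}
It is essential that different families have different labels. If all labels were equal to $g$, every edge of $Z$ would preserve the cyclic word $sz^gtz^gs\inv z^gt\inv z^g$. This word is the boundary of a one-holed torus with a cone point, and no element of $Q$ would be atoroidal. Thus the moves of each single family are geometric, but nearby families are geometric for different surface structures.
\end{rem}

\section{The limit set and the extension}\label{s:ext}

For the extension we use the following result.

\begin{thm}[Dowdall-Taylor {\cite[Theorem 1.1]{DT}}]\label{thm:DT}
Let $N\ge3$, and let $\Gamma\le\Out(F_N)$ be a convex cocompact subgroup whose elements of infinite order are atoroidal. Then the preimage of $\Gamma$ in $\Aut(F_N)$ is word-hyperbolic.
\end{thm}

\begin{proof}[Proof of Corollary~\ref{cor:ext}]
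The graph $\FF_{2p}$ is Gromov-hyperbolic \cite{BF14}. So the quasi-isometric embedding $Q\to\FF_{2p}$ extends to a topological embedding of the circle $\partial Q$, whose image is the limit set. This proves (1). Part (2) follows from Theorems~\ref{main} and~\ref{thm:DT}.
\end{proof}

The points of $\partial\FF_N$ are equivalence classes of arational $\R$-trees \cite{BR,Ha}. The trees fixed by the nontrivial elements of $Q$ are thus dense in a circle of such classes, whereas for a Schottky group they are dense in a Cantor set.

\end{document}
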